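\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\setlist[enumerate,1]{label=\roman*., leftmargin=8mm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mb}{\mathbf}
\newcommand{\bs}{\boldsymbol}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rr}{\mathfrak{r}}

\title{Nonlinear stability and instability of liquid Lane--Emden stars}
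\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liquid Lane--Emden stars are the spherical steady states of the free boundary Euler--Poisson system with pressure $p=\rho^\gamma-1$, $1\le\gamma\le2$. They are known to be linearly stable until the central density $\kappa$ reaches the first maximum $\kappa_*$ of the mass. We study their nonlinear stability in the energy topology. For $\gamma\ge6/5$ we prove that every star with $\kappa<\kappa_*$ is stable against all small perturbations, with no assumption of symmetry or irrotationality. We also prove that every star with $\kappa\ge\kappa_*$ is unstable, including the star at $\kappa_*$, which has no growing mode. Both results hold for classical solutions and for dissipative weak solutions. For $\gamma>6/5$ we construct solutions of the latter kind, so that neither result is conditional on existence. For $\gamma<6/5$ we show that no star is stable: there are smooth solutions that start arbitrarily close to it and move arbitrarily far away. In this range $\kappa_*$ is again the exact threshold once concentration of mass is excluded in a scale invariant norm.
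\end{abstract}

\section{Introduction}

\subsection{The Euler--Poisson system}

A self-gravitating liquid filling a bounded domain $\Omega(t)\subset\R^3$ has a density $\rho$, a velocity $\mb u$ and a gravitational potential $\phi$ which satisfy
\begin{equation}\label{EP}
\begin{aligned}
\partial_t\rho+\dv(\rho\mb u)&=0&&\text{in }\Omega(t),\\
\rho(\partial_t+\mb u\cdot\nabla)\mb u+\nabla p(\rho)+\rho\nabla\phi&=\mb 0&&\text{in }\Omega(t),\\
\Delta\phi&=4\pi\rho&&\text{in }\R^3.
\end{aligned}
\end{equation}
Here $\rho=0$ outside $\Omega(t)$, $\phi$ vanishes at infinity, and $p(\rho)=\rho^\gamma-1$ with $\gamma\in[1,2]$. The boundary moves with the fluid and the pressure vanishes on it, so the density jumps there from $1$ to $0$. The enthalpy and the internal energy density are
\[
h(\rho)=\int_1^\rho\gamma s^{\gamma-2}\dd s,\qquad e(\rho)=\int_1^\rho h(s)\dd s\ge0 .
\]
In particular $e(0)=1$ and
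\begin{equation}\label{pe}
p(\rho)=\rho h(\rho)-e(\rho)=(\gamma-1)e(\rho)+\gamma(\rho-1).
\end{equation}

\subsection{Lane--Emden stars}

For each central density $\kappa>1$ the equation of hydrostatic balance
\begin{equation}\label{LE}
\partial_r h(\bar\rho)=-\frac{\bar m(r)}{r^2},\qquad \bar m(r)=4\pi\int_0^rs^2\bar\rho(s)\dd s,\qquad\bar\rho(0)=\kappa,
\end{equation}
has a unique decreasing solution. It is smooth in $(\mb x,\kappa)$ and reaches the value $1$ at a finite radius $R=R_\kappa$; see \cite{Lam1}. Extended by zero outside $B_R$, it is the \emph{liquid Lane--Emden star} $\bar\rho$, with mass $M_\kappa$ and potential $\bar\phi$. We put
\[
\mu:=\bar\phi(R),\qquad\bar h:=\mu-\bar\phi\in C^1(\R^3),\qquad\bar\alpha:=\mb 1_{B_R},\qquad\bar p:=\bar\alpha\,p(\bar\rho).
\]
Thus $\bar h=h(\bar\rho)>0$ in $B_R$ and $\bar h<0$ outside $\bar B_R$. Define
\begin{equation}\label{kstar}
j(\kappa):=1-\frac{(4-3\gamma)M_\kappa^2}{8\pi\gamma R_\kappa^4},\qquad\kappa_*=\kappa_*(\gamma):=\inf\{\kappa>1:j(\kappa)=0\}\in(1,\infty].
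\end{equation}
We shall see that $\kappa_*$ is finite exactly when $\gamma<4/3$, and that it is then the first maximum of $\kappa\mapsto M_\kappa$. For $\gamma=6/5$ the profile is explicit, $j(\kappa)=(4-\kappa^{2/5})/3$, and $\kappa_*=32$.

\subsection{History and Background}

The same profiles describe gas spheres confined by a constant external pressure. In that setting the limiting mass was found by Ebert \cite{Ebert} and Bonnor \cite{Bonnor} for $\gamma=1$, where $\kappa_*\approx14$, and was studied for polytropes by Horedt \cite{Horedt}.

For gaseous stars, whose density vanishes continuously at the boundary, much is known about the nonlinear problem. Rein \cite{Rein} proved stability of energy minimisers, conditional on the existence of solutions, and Jang \cite{Jang1,Jang2} proved instability for $6/5\le\gamma<4/3$. Lin and Zeng \cite{LZ} established a turning point principle for general pressure laws. Away from the extrema of the mass, Lin, Wang and Zhu \cite{LWZ} showed that linear stability implies nonlinear stability, conditionally in general and unconditionally in spherical symmetry. Lin and Wu \cite{LW} obtained nonlinear instability on the unstable branches, again away from the extrema.

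For liquid stars, local well-posedness is due to Ginsberg, Lindblad and Luo \cite{GLL}. Lam \cite{Lam1} proved radial linear stability when $\gamma\ge4/3$ or $\kappa$ is close to $1$, and linear instability when $\gamma<4/3$ and $\kappa$ is large. In the latter regime Hao and Miao \cite{HM} proved nonlinear instability within classical solutions. The starting point of the present paper is the main theorem of \cite{Lam2}. It states that, when $\gamma\ge4/3$ or $\kappa$ is close to $1$, the linearised operator $\mb L$ is non-negative on all displacements $\bs\theta$, and controls $\dv(\bar\rho\bs\theta)$ modulo translations. Lam \cite{Lam3} then proved a turning point principle, which counts the growing modes and places the onset of radial and non-radial linear instability at the first maximum of the mass. Hao and Xu \cite{HX} have a relativistic counterpart.

We know of no earlier nonlinear stability theorem for liquid Lane--Emden stars. The linear theory does not immediately suggest one. It is shown in \cite{Lam2} that the linearised system has infinitely many linearly growing rotational solutions, and that $\mb L$ does not control $\nabla\bs\theta$ even for irrotational $\bs\theta$. We avoid both difficulties by working in Eulerian variables and proving coercivity for the energy itself, with no regularity required of the fluid domain.

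\subsection{Notations}

We write $r=|\mb x|$ and $\mb e_r=\mb x/r$, and set $\dv\theta:=\theta'+2\theta/r$ for a function $\theta(r)$. Integrals without a domain are over $\R^3$. For a signed density or measure $\sigma$ with potential $\phi_\sigma=-|\cdot|^{-1}*\sigma$, let
\[
D(\sigma):=\frac1{4\pi}\int|\nabla\phi_\sigma|^2,\qquad\mb G[\sigma]:=\frac1{4\pi}\Big(\nabla\phi_\sigma\otimes\nabla\phi_\sigma-\frac12|\nabla\phi_\sigma|^2I\Big).
\]
Then $\dv\mb G[\sigma]=\sigma\nabla\phi_\sigma$ for regular $\sigma$. We use $D^{1/2}$ as the norm of $\dot H^{-1}(\R^3)\supset L^{6/5}(\R^3)$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $\gamma$ and $\kappa$ unless we say otherwise.

\section{Formulation and results}

\subsection{Perturbation of liquid Lane--Emden stars}

We replace the domain $\Omega$ by a liquid volume fraction $\alpha$. A \emph{state} is a triple $U=(\rho,\alpha,\mb u)$ on $\R^3$ with $0\le\alpha\le1$ and $\rho=\alpha\varrho$ for some $\varrho\ge0$, such that $\rho$, $\rho|\mb u|^2$ and $\alpha e(\varrho)$ are integrable and $D(\rho)<\infty$. Its mass and energy are
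\[
M(U)=\int\rho,\qquad E(U)=\int\Big(\frac12\rho|\mb u|^2+\alpha e(\varrho)\Big)-\frac12D(\rho).
\]
The star is the state $\bar U=(\bar\rho,\bar\alpha,\mb 0)$. Since $e(\varrho)+\varrho\gtrsim1$, the function $\alpha$ is integrable. By \eqref{pe}, so is the pressure
\begin{equation}\label{press}
\alpha p(\varrho)=(\gamma-1)\alpha e(\varrho)+\gamma(\rho-\alpha).
\end{equation}

\begin{definition}[Admissible solutions]\label{adm}
An admissible solution on $[0,T]$ or $[0,\infty)$ is a measurable family of states $U(t)$ and of non-negative symmetric matrix valued measures $\rr(t)$ such that:
\begin{enumerate}[a)]
\item $t\mapsto\rho(t)$ is continuous in $\dot H^{-1}$, and $M(U(t))$ is constant;
\item in the sense of distributions, with the initial data given by $U(0)$,
\[
\partial_t\rho+\dv(\rho\mb u)=0,\qquad\partial_t(\rho\mb u)+\dv\big(\rho\mb u\otimes\mb u+\alpha p(\varrho)I+\mb G[\rho]+\rr\big)=\mb 0;
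\]
\item $E(U(t))+\frac13|\rr(t)|\le E(U(0))$ for almost every $t$, where $|\rr|:=\tr\rr(\R^3)$.
\end{enumerate}
\end{definition}

Classical solutions of \eqref{EP} are admissible, with $\alpha=\mb 1_{\Omega(t)}$ and $\rr=0$. So are weak solutions with shocks, if they satisfy a) and do not gain energy. The choice $\alpha=\min\{\rho,1\}$ gives the cavitating liquid, with pressure $(\rho^\gamma-1)_+$. The defect $\rr$ is included as in the theory of dissipative solutions \cite{BFH,CDGS}. A reader interested only in classical solutions may take $\alpha=\mb 1_{\Omega(t)}$ and $\rr=0$ everywhere outside the appendix.

\begin{lemma}[Relative energy]\label{rel}
For a state $U$ put $\sigma:=\rho-\bar\rho$, $\iota:=\alpha e(\varrho)-\bar h\rho+\bar p$ and $\I:=\int\iota$. Let $e(a|b):=e(a)-e(b)-h(b)(a-b)\ge0$. Then
\begin{equation}\label{iota}
\iota=\begin{cases}\alpha\,e(\varrho|\bar\rho)+(1-\alpha)\bar p&\text{in }B_R,\\ \alpha\,e(\varrho)+|\bar h|\rho&\text{outside }B_R,\end{cases}
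\end{equation}
so that $\iota\ge0$, and
\begin{equation}\label{H}
\HH(U):=E(U)-E(\bar U)-\mu\,(M(U)-M_\kappa)=\frac12\int\rho|\mb u|^2+\I-\frac12D(\sigma).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{pe}, $\bar p=\bar h\bar\rho-\bar\alpha e(\bar\rho)$. This gives \eqref{iota}, and also $\iota=\alpha e(\varrho)-\bar\alpha e(\bar\rho)-\bar h\sigma$. Now use $\frac12D(\bar\rho)-\frac12D(\rho)=\int\sigma(\mu-\bar h)-\frac12D(\sigma)$.
\end{proof}

We measure the distance to the star by
\[
\E(U):=\frac12\int\rho|\mb u|^2+\I+D(\sigma).
\]
Since the star may drift, we also use
\[
\E_*(U):=\inf_{\mb y\in\R^3}\E(U(\cdot+\mb y)),\qquad N(\rho):=\inf_{\mb y\in\R^3}D(\rho(\cdot+\mb y)-\bar\rho)\le\E_*(U).
\]
When it is small, $\E$ controls $\|\rho-\bar\rho\|_{L^1}^2$ and the squared volume of $\Omega\triangle B_R$ (Lemma \ref{control}). Finally, concentration of mass is measured by
\[
\T(\rho):=\|\rho\mb 1_{\{\rho>2\kappa\}}\|_{L^q}^{2-\gamma},\quad q=\tfrac32(2-\gamma),\quad\text{if }\gamma<\tfrac65;\qquad\T(\rho):=0\quad\text{if }\gamma\ge\tfrac65.
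\]
The $L^q$ norm is invariant under the scaling $\rho\mapsto\lambda\rho(\lambda^{1-\gamma/2}\,\cdot)$ of the interior equations.

\subsection{Main results}

\begin{theorem}[Nonlinear stability and instability]\label{main}
Let $\gamma\in[1,2]$ and $\kappa>1$. There are constants $\delta,\eta,C>0$ for which the following hold.
\begin{enumerate}
\item Let $\gamma\ge6/5$ and $\kappa<\kappa_*$. Every admissible solution with $\E_*(U(0))\le\delta$ satisfies
\[
\E_*(U(t))+|\rr(t)|\le C\,\E_*(U(0))\qquad\text{for almost every }t.
\]
\item Let $\gamma\ge6/5$ and $\kappa\ge\kappa_*$. For each small $\eps>0$ there is a radial state $U_\eps$, smooth on $\bar B_R$, with $\alpha=\bar\alpha$ and $\E(U_\eps)\le C\eps^2$, such that every radial admissible solution on $[0,T_\eps]$ starting from $U_\eps$ has $\max_tN(\rho(t))>\delta$. Here
\[
T_\eps=C\log(1/\eps)\quad\text{if }\kappa>\kappa_*,\qquad T_\eps=C\eps^{-1/2}\quad\text{if }\kappa=\kappa_*.
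\]
\item Let $\gamma<6/5$, with $\kappa$ arbitrary. For each small $\eps>0$ there is a smooth radial solution of \eqref{EP} on an interval $[0,T]$, $T<\eps$, with $\Omega(t)=B_R$, such that
\[
\E(U(0))\le C\eps\qquad\text{and}\qquad N(\rho(T))\ge(C\eps)^{-1}.
\]
\item Let $\gamma<6/5$. The conclusions of i (for $\kappa<\kappa_*$) and ii (for $\kappa\ge\kappa_*$) hold for those solutions which satisfy $\T(\rho(t))\le\eta$ for almost every $t$.
\end{enumerate}
\end{theorem}

The proof occupies Section \ref{proof}. The next result, proved in the appendix, supplies solutions to which the theorem applies.

\begin{theorem}[Existence]\label{exist}
Let $\gamma>6/5$, let $U_0$ be a state and let $K>D(\rho_0)$. There is an admissible solution starting from $U_0$ which either is global, or is defined on some $[0,T]$ and has $D(\rho(T))=K$. It can be taken radial if $U_0$ is radial.
\end{theorem}

Call the star \emph{stable} if for every $\eps>0$ all admissible solutions with $\E_*(U(0))$ small enough satisfy $\E_*(U(t))\le\eps$ for almost every $t$.

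\begin{corollary}[Classification]\label{class}
For $\gamma\ne6/5$, the star is stable if and only if $\gamma>6/5$ and $\kappa<\kappa_*$. In that case every state with $\E_*$ small launches a global admissible solution. For $\gamma=6/5$, the star is stable if $\kappa<32$.
\end{corollary}
\begin{proof}
Stability follows from part i of Theorem \ref{main}, and its failure for $\gamma<6/5$ from part iii. Let $\gamma>6/5$ and apply Theorem \ref{exist} with $K$ large. The second alternative makes $N(\rho(T))$ large. If $\kappa<\kappa_*$, this is excluded by part i and the continuity of $N(\rho(t))$. If $\kappa\ge\kappa_*$ and $U_0=U_\eps$, then either alternative gives a solution along which $N$ exceeds $\delta$.
\end{proof}

\begin{remark}[Scope]
Global existence is obtained only in the class of Definition \ref{adm}. We do not claim it for classical solutions, or with $\rr=0$. Theorem \ref{exist} does not cover $\gamma=6/5$. Hence for $\gamma=6/5$ and $\kappa\ge32$ the instability is conditional: each radial solution with data $U_\eps$ leaves the neighbourhood or ceases to exist by time $T_\eps$. The instability in part iv is conditional in the same sense.
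\end{remark}

\begin{remark}[Bounded densities]
If $\rho\le K$, then \eqref{pointwise} below gives $\|\rho\mb 1_{\{\rho>2\kappa\}}\|_{L^q}^q\lesssim K^{q-1}\I$. The proof of part iv uses the bound on $\T$ only at times when $\I$ is small. So part iv also holds for solutions whose density is bounded by any fixed $K$, with $\delta$ depending on $K$. In particular the densities in part iii are necessarily large on a small set.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{proof}

The central estimate is Proposition \ref{coercive}, a nonlinear version of the coercivity of $\mb L$. The energy cannot simply be Taylor expanded, because moving the boundary changes the density by an amount of order one. We show instead that any sequence of small perturbations, suitably normalised, converges in $\dot H^{-1}$ to the sum of a bulk density and a surface density, and that the linear energy of the limit is a lower bound. The lower bound comes from convex duality, which was used for gaseous stars in \cite{LWZ}. Here the dual function has a corner, and the corner produces the surface term.

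For instability we test the momentum equation with an eigenfunction of $\mb L$. By the identity \eqref{press} and the liquid boundary condition, the nonlinear error is bounded by the energy alone. Thus finitely many moments of an admissible solution satisfy an approximate ODE. At $\kappa=\kappa_*$ we add a little mass, so that no nearby equilibrium has the same mass, and one moment then has a uniformly positive acceleration. Part iii has a different cause, the free fall of a small dense core.

\subsection{The second variation}

Define a finite measure on $\bar B_R$ and a quadratic form on $L^2(\nu)$ by
\[
\dd\nu:=\frac{\mb 1_{B_R}\dd\mb x}{h'(\bar\rho)}+\frac{\dd S|_{\partial B_R}}{|\bar h'(R)|},\qquad Q(f):=\int f^2\dd\nu-D(f\nu).
\]
For a displacement $\bs\theta\in H^2(B_R)$, the distribution $-\dv(\bar\rho\bs\theta)$ on $\R^3$ has the form $f\nu$. If $\dv\bs\theta=0$ on $\partial B_R$, then $Q(f)$ is the form $\langle\mb L\bs\theta,\bs\theta\rangle_{\bar\rho}$ of \cite{Lam2}.

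The next two lemmas are in substance contained in \cite{Lam2,Lam3}. We need them on all of $L^2(\nu)$, and we need the mass maximum to be non-degenerate, so we include short proofs. The first is a Perron--Frobenius argument familiar from the Hartree equation \cite{Lenzmann}.

\begin{lemma}[Non-radial modes]\label{nonradial}
The form $Q$ splits over spherical harmonics. On the orthogonal complement of the radial functions it is non-negative, and it vanishes only on the span of $\partial_1\bar h,\partial_2\bar h,\partial_3\bar h$.
\end{lemma}
\begin{proof}
Let $\nu_0$ be the radial part of $\nu$. By the multipole expansion,
\[
Q(f(r)Y_{lm})=\int f^2\dd\nu_0-\iint k_l(r,s)f(r)f(s)\dd\nu_0\dd\nu_0,\qquad k_l=\frac{4\pi}{2l+1}\frac{\min\{r,s\}^l}{\max\{r,s\}^{l+1}}.
\]
We have $\Delta\bar h=-4\pi\bar\rho$, and $\partial_i\bar\rho=(\partial_i\bar h)\nu$ as distributions. Hence $f_1:=-\bar h'>0$ satisfies $f_1(r)=\int k_1(r,s)f_1(s)\dd\nu_0(s)$. It follows that
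\[
Q(fY_{1m})=\frac12\iint k_1(r,s)f_1(r)f_1(s)\Big(\frac{f(r)}{f_1(r)}-\frac{f(s)}{f_1(s)}\Big)^2\dd\nu_0\dd\nu_0 ,
\]
which proves the claim for $l=1$. For $l\ge2$ we have $0\le k_l\le\frac35k_1$. The case $l=1$, applied to $|f|$, then gives $Q(fY_{lm})\ge\frac25\int f^2\dd\nu_0$.
\end{proof}

Radial functions $f$ with $\int f\dd\nu=0$ correspond bijectively, through $f\nu=-\dv(\bar\rho\theta\mb e_r)$, to functions $\theta(r)$ with $\theta\mb e_r\in H^1(B_R)$. We have $\partial_r\phi_{f\nu}=-4\pi\bar\rho\theta$. Integrating by parts and using $(r^2\bar h')'=-4\pi r^2\bar\rho$ gives
\begin{equation}\label{Qrad}
\begin{aligned}
Q(f)&=\int_{B_R}\Big(h'(\bar\rho)(\dv(\bar\rho\theta))^2-4\pi\bar\rho^2\theta^2\Big)+4\pi R^2|\bar h'(R)|\theta(R)^2\\
&=\int_{B_R}\Big(\gamma\bar\rho^\gamma(\dv\theta)^2-\frac{4\bar\rho\bar m}{r^3}\theta^2\Big).
\end{aligned}
\end{equation}
The form domain embeds compactly in $L^2(B_R,\bar\rho\dd\mb x)$. So this is the form of a self-adjoint operator with discrete spectrum, bounded below, namely
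\[
L\theta=-\frac1{\bar\rho}\big(\gamma\bar\rho^\gamma\dv\theta\big)'-\frac{4\bar m}{r^3}\theta,\qquad\dv\theta(R)=0 .
\]
For each eigenfunction $\theta$, the field $\theta\mb e_r$ is smooth on $\bar B_R$ by elliptic regularity.

\begin{lemma}[Radial modes]\label{radial}
Let $\theta_\kappa:=-\partial_\kappa\bar m/(4\pi r^2\bar\rho)$ in $B_R$.
\begin{enumerate}
\item If $\kappa<\kappa_*$, the form \eqref{Qrad} is positive definite and $\partial_\kappa M_\kappa>0$.
\item If $\kappa=\kappa_*$, it is non-negative with kernel spanned by $\theta_\kappa$. Moreover $\theta_\kappa(R)<0$ and $\partial_\kappa M_\kappa=0>\partial_\kappa^2M_\kappa$.
\item If $\kappa>\kappa_*$, it takes a negative value.
\end{enumerate}
Finally, $\kappa_*<\infty$ if and only if $\gamma<4/3$.
\end{lemma}
\begin{proof}
Differentiating \eqref{LE} in $\kappa$ shows that $\theta_\kappa$ solves the ODE $L\theta_\kappa=0$. The scaling symmetry of \eqref{LE} gives
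\[
\kappa\partial_\kappa\bar\rho=\bar\rho+(1-\tfrac\gamma2)r\bar\rho',\qquad\kappa\partial_\kappa\bar m=(\tfrac{3\gamma}2-2)\bar m+(1-\tfrac\gamma2)r\bar m' .
\]
Since $\dv(\bar\rho\theta_\kappa)=-\partial_\kappa\bar\rho$, we obtain
\begin{equation}\label{J}
-\kappa\dv\theta_\kappa=1-\frac{(4-3\gamma)\bar m^2}{8\pi\gamma r^4\bar\rho^\gamma}=j\big(\kappa/\bar\rho(r)\big).
\end{equation}
The last equality holds because the middle expression is scale invariant, and $\bar\rho|_{B_r}$ rescales to the star with central density $\kappa/\bar\rho(r)$. Differentiating $\bar\rho(R_\kappa)=1$ and $M_\kappa=\bar m(R_\kappa)$ gives
\[
\partial_\kappa M_\kappa=\frac{4\pi R^2}{\kappa|\bar\rho'(R)|}\,j(\kappa).
\]

Let $\kappa\le\kappa_*$, and put $y_0=r^2\theta_\kappa$ and $y=r^2\theta$. By \eqref{J}, $y_0'<0$ on $(0,R)$, so $y_0<0$ on $(0,R]$. Using $L\theta_\kappa=0$, we can write \eqref{Qrad} as
\[
4\pi\int_0^R\frac{\gamma\bar\rho^\gamma}{r^2}\,y_0^2\,\big((y/y_0)'\big)^2\dd r+\frac{4\pi\gamma}{R^2}\frac{y_0'(R)}{y_0(R)}\,y(R)^2 .
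\]
There is no term at the origin, since $y^2=o(r^3)$ and $y_0'/y_0=O(1/r)$ there. The coefficient of $y(R)^2$ is a positive multiple of $j(\kappa)$. This proves the statements about the form in i and ii. At $\kappa_*$ the equation $L\theta_\kappa=0$ and the sign of $\theta_\kappa(R)$ give $(\dv\theta_\kappa)'(R)>0$. Hence $j'(\kappa_*)<0$ by \eqref{J}, and so $\partial_\kappa^2M_\kappa<0$.

Let $\kappa>\kappa_*$, and define $r_*<R$ by $\bar\rho(r_*)=\kappa/\kappa_*$. Take $\theta=\theta_\kappa$ for $r\le r_*$ and $\theta=\theta_\kappa(r_*)r_*^2/r^2$ for $r\ge r_*$. The ball $B_{r_*}$ contributes zero to the last integral in \eqref{Qrad}. The shell contributes a negative amount, because $\dv\theta=0$ and $\theta\neq0$ there.

If $\gamma\ge4/3$ then $j\ge1$, so $\kappa_*=\infty$. If $\gamma<4/3$, then by \cite[Theorem 1.2]{Lam1} the operator $L$ has a negative eigenvalue for all large $\kappa$. So $\kappa_*<\infty$ by i.
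\end{proof}

\subsection{Coercivity of the energy}

In this subsection we allow the reference star to have any central density $\kappa'$ close to $\kappa$. All quantities are taken relative to that star, except that $\T$ is still defined with $\kappa$. The constants are uniform in $\kappa'$. Put $\varpi:=\min\{|r-R|,1\}$.

\begin{lemma}[Bounds from the internal energy]\label{control}
If $\I\le1$, then
\begin{equation}\label{L1}
\int\varpi|\alpha-\bar\alpha|+\int_{r>R}\varpi\rho\lesssim\I,\qquad\|\sigma\|_{L^1}+\|\alpha-\bar\alpha\|_{L^1}\lesssim\I^{1/2}.
\end{equation}
Moreover $\sigma=\sigma'+\sigma''$, where for all $\psi\in\dot H^1$
\begin{equation}\label{split}
\Big|\int\sigma'\psi\Big|\lesssim\I^{1/2}\|\psi\|_{L^2(B_{2R})}^{1/2}\|\psi\|_{H^1(B_{2R})}^{1/2},\qquad\|\sigma''\|_{L^{6/5}}^2\lesssim\I\,\big(\I^{2/3}+\T(\rho)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\hat\rho=\max\{\bar\rho,1\}$, so that $\sigma=\alpha(\varrho-\hat\rho)+(\alpha-\bar\alpha)\hat\rho$. We have $|\bar h|\gtrsim\varpi$ everywhere and $\bar p\gtrsim\varpi$ in $B_R$. Also $e(\varrho)+\varrho\gtrsim1$ and $e(a|b)\ge\frac\gamma2\max\{a,b\}^{\gamma-2}(a-b)^2$. So \eqref{iota} gives
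\begin{equation}\label{pointwise}
\iota\gtrsim\alpha(\varrho-\hat\rho)^2\mb 1_{\{\varrho\le2\kappa\}}+\alpha\varrho^\gamma\mb 1_{\{\varrho>2\kappa\}}+\varpi|\alpha-\bar\alpha|+\varpi\rho\mb 1_{\{r>R\}}.
\end{equation}
This proves the first bound in \eqref{L1}. Write $\sigma=\sigma_1+\sigma_2+\sigma_3+\sigma_4$, where
\[
\sigma_1=\alpha(\varrho-\hat\rho)\mb 1_{\{\varrho\le2\kappa,\ r<2R\}},\quad\sigma_2=(\alpha-\bar\alpha)\hat\rho\,\mb 1_{\{R/2<r<2R\}},\quad\sigma_3=\alpha(\varrho-\hat\rho)\mb 1_{\{\rho>2\kappa\}} .
\]
By \eqref{pointwise} and $\alpha\le1$,
\[
\sigma_1^2\lesssim\iota,\qquad\sigma_3+\sigma_3^\gamma\lesssim\iota,\qquad|\sigma_4|\lesssim\min\{1,\iota\}.
\]

To estimate $\sigma_2$, let $l(\omega)=\int_{R/2}^{2R}|\alpha-\bar\alpha|(r\omega)\dd r$ for $\omega\in S^2$. Since $|\alpha-\bar\alpha|\le1$, the bathtub principle gives
\[
\int_{R/2}^{2R}|r-R|\,|\alpha-\bar\alpha|(r\omega)\dd r\ge\frac14l(\omega)^2 .
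\]
Hence $\|l\|_{L^2(S^2)}\lesssim\I^{1/2}$, and the second bound in \eqref{L1} follows. The one-dimensional Sobolev inequality on each ray gives
\[
\Big|\int\sigma_2\psi\Big|\lesssim\|l\|_{L^2(S^2)}\Big\|\sup_{R/2<r<2R}|\psi(r\,\cdot)|\Big\|_{L^2(S^2)}\lesssim\I^{1/2}\|\psi\|_{L^2(B_{2R})}^{1/2}\|\psi\|_{H^1(B_{2R})}^{1/2}.
\]

Take $\sigma'=\sigma_1+\sigma_2$ and $\sigma''=\sigma_3+\sigma_4$. We have $\|\sigma_4\|_{L^{6/5}}^2\lesssim\I^{5/3}$, and the same bound holds for $\sigma_3$ if $\gamma\ge6/5$. If $\gamma<6/5$, H\"older's inequality and $0\le\sigma_3\le\rho$ give
\[
\|\sigma_3\|_{L^{6/5}}^2\le\|\sigma_3\|_{L^\gamma}^\gamma\|\sigma_3\|_{L^q}^{2-\gamma}\lesssim\I\,\T(\rho).\qedhere
\]
\end{proof}

\begin{lemma}[Compactness and lower bound]\label{compact}
Let $U_n$ be states, compared with stars of central density $\kappa_n\to\kappa$. Suppose that $\I_n\le\eps_n^2\to0$ and $\T(\rho_n)\to0$. Then there is $f\in L^2(\nu)$ such that, along a subsequence, $\sigma_n/\eps_n\to f\nu$ both in $\dot H^{-1}$ and against bounded continuous functions, and
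\[
\frac12\int f^2\dd\nu\le\liminf\frac{\I_n}{\eps_n^2}.
\]
\end{lemma}
\begin{proof}
By \eqref{L1}, $\sigma_n/\eps_n$ is bounded in $L^1$ and its mass outside $B_{2R}$ tends to zero. So a subsequence converges to a finite measure $\sigma_\infty$ against bounded continuous functions.

By \eqref{split}, $\sigma_n''/\eps_n\to0$ in $\dot H^{-1}$, and $\sigma_n'/\eps_n$ is bounded there. Hence $\Lambda_n:=\sigma_n'/\eps_n-\sigma_\infty$ tends weakly to zero in $\dot H^{-1}$, and it satisfies $|\Lambda_n(\psi)|^2\lesssim\|\psi\|_{L^2(B_{3R})}\|\psi\|_{H^1(B_{3R})}$. Choose unit vectors $\psi_n\in\dot H^1$ at which $\Lambda_n$ attains its norm, and pass to a weak limit $\psi_\infty$. Then $\Lambda_n(\psi_\infty)\to0$, and $\Lambda_n(\psi_n-\psi_\infty)\to0$ by Rellich's theorem. So the convergence is strong.

For the lower bound, let $P(H)=p(h^{-1}(H))$ for $H\ge0$ and $P(H)=0$ for $H\le0$. Convexity and non-negativity of $e$ give $\alpha(\varrho H-e(\varrho))\le P(H)$ for all $H\in\R$. Also $P(\bar h)=\bar p$, and $P'(\bar h)=\bar\rho$ off $\partial B_R$. Taking $H=\bar h_n+\eps_n\psi$ with $\psi\in C_c^\infty(\R^3)$, we get
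\begin{equation}\label{dual}
\I_n\ge\eps_n\int\sigma_n\psi-\int\Big(P(\bar h_n+\eps_n\psi)-P(\bar h_n)-\eps_n\psi P'(\bar h_n)\Big).
\end{equation}
Write $P(H)=H_++P_1(H)$. The function $P_1$ is locally $C^{1,1}$, with $P_1''=\mb 1_{\{H>0\}}/h'(h^{-1}(H))$. By dominated convergence, it contributes
\[
\frac{\eps_n^2}2\int_{B_R}\frac{\psi^2}{h'(\bar\rho)}+o(\eps_n^2)
\]
to the last integral in \eqref{dual}. The integrand coming from $H_+$ equals $(\eps_n|\psi|-|\bar h_n|)_+$ where $\psi\bar h_n<0$, and vanishes almost everywhere else. It is supported where $|r-R_n|\lesssim_\psi\eps_n$. Since $\bar h_n\to\bar h$ in $C^1$, the substitution $r=R_n+\eps_nt$ shows that its integral is
\[
\frac{\eps_n^2}2\int_{\partial B_R}\frac{\psi^2}{|\bar h'(R)|}\dd S+o(\eps_n^2).
\]
Therefore
\[
\int\psi\dd\sigma_\infty-\frac12\int\psi^2\dd\nu\le\liminf\frac{\I_n}{\eps_n^2}\qquad\text{for all }\psi\in C_c^\infty(\R^3).
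\]
By the Riesz representation theorem, $\sigma_\infty=f\nu$ with $f\in L^2(\nu)$ satisfying the stated bound.
\end{proof}

\begin{proposition}[Nonlinear coercivity]\label{coercive}
Let $F_1,\dots,F_k$ be bounded continuous functions. Suppose that, for the star of central density $\kappa$, we have $Q(f)>0$ whenever $f\ne0$ and $\int f\dd\nu=\int fF_i\dd\nu=0$ for all $i$. Then there are $\delta_0,C_0>0$ such that
\begin{equation}\label{coer}
\HH(U)+C_0\Big(\Big|\int\sigma\Big|^2+\sum_{i=1}^k\Big|\int\sigma F_i\Big|^2\Big)\ge C_0^{-1}\E(U)
\end{equation}
whenever $|\kappa'-\kappa|$, $D(\sigma)$ and $\T(\rho)$ are at most $\delta_0$. If the hypothesis holds only for radial $f$, then \eqref{coer} holds for radial $\rho$.
\end{proposition}
\begin{proof}
By \eqref{H} we may take $\mb u=\mb 0$. If $\I\ge D(\sigma)$, then $\HH\ge\E/4$. So if the claim fails, there are states $U_n$ and central densities $\kappa_n\to\kappa$ with $\T(\rho_n)\to0$, $\I_n<\eps_n^2:=D(\sigma_n)\to0$ and
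\[
\I_n-\frac12\eps_n^2+n\Big(\Big|\int\sigma_n\Big|^2+\sum_i\Big|\int\sigma_nF_i\Big|^2\Big)\le\frac2n\eps_n^2 .
\]
The limit $f$ from Lemma \ref{compact} satisfies $D(f\nu)=1$, $\int f\dd\nu=\int fF_i\dd\nu=0$ and $\int f^2\dd\nu\le1$. It is radial if the $\rho_n$ are. Thus $f\ne0$ and $Q(f)\le0$, a contradiction.
\end{proof}

\subsection{Instability for $\kappa\ge\kappa_*$}

Let $\theta$ be an eigenfunction of $L$ with eigenvalue $-\lambda\le0$, and extend it by $\theta(R)R^2/r^2$ for $r>R$. Put
\[
\bs\xi=\theta\mb e_r,\qquad F(r)=-\int_r^\infty\theta\dd s,\qquad\text{so that }\nabla F=\bs\xi.
\]
The boundary condition $\dv\theta(R)=0$ ensures that $\bs\xi\in C^1(\R^3)$ and $|\dv\bs\xi|\lesssim\varpi$. The function $F$ is bounded and lies in $\dot H^1$. If $f\nu=-\dv(\bar\rho\tilde\theta\mb e_r)$, then
\begin{equation}\label{pair}
\int fF\dd\nu=\int_{B_R}\bar\rho\,\theta\tilde\theta .
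\end{equation}
A subscript $s$ will indicate quantities taken relative to the star of central density $\kappa+s$. The field $\bs\xi$ stays fixed.

\begin{lemma}[Moment equation]\label{moment}
For an admissible solution, $a(t):=\int(\rho(t)-\bar\rho)F$ lies in $W^{2,\infty}_{\rm loc}$, and $a'(0)=\int\rho(0)\mb u(0)\cdot\bs\xi$. There is a constant $c_0$ such that, for almost every $t$ and all small $s$ with $\E_s\le1$,
\[
a''=\int\sigma_s\,(\lambda F+c_0)+O\big(\E_s+|\rr|+|s|\E_s^{1/2}\big).
\]
If $\lambda=0$, then $c_0=\theta(R)\bar h'(R)$.
\end{lemma}
\begin{proof}
By a) and c) of Definition \ref{adm}, all terms of the stress are bounded in total variation, locally uniformly in time. After cutting off and mollifying, we may therefore test the two equations with $F$ and $\bs\xi$. This gives $a'=\int\rho\mb u\cdot\bs\xi$ and
\[
a''=\int\big(\alpha p(\varrho)\dv\bs\xi+\mb G[\rho]:\nabla\bs\xi\big)+O(\E_s+|\rr|).
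\]
The integral vanishes for the steady state $\bar U_s$, which we subtract. By \eqref{press} and the proof of Lemma \ref{rel}, we have the exact identity
\[
\alpha p(\varrho)-\bar p_s=(\gamma-1)\iota_s+\big((\gamma-1)\bar h_s+\gamma\big)\sigma_s-\gamma(\alpha-\bar\alpha_s).
\]
Next let $\Phi_s(r)=4\pi\int_r^\infty\bar\rho_s\theta$, so that $\nabla\Phi_s=-4\pi\bar\rho_s\bs\xi$. Since $\mb G$ is quadratic,
\begin{align*}
\int(\mb G[\rho]-\mb G[\bar\rho_s]):\nabla\bs\xi&=-\int(\sigma_s\nabla\bar\phi_s+\bar\rho_s\nabla\phi_{\sigma_s})\cdot\bs\xi+O(D(\sigma_s))\\
&=\int\sigma_s(\theta\bar h_s'-\Phi_s)+O(D(\sigma_s)).
\end{align*}
Hence
\[
a''=\int\sigma_sW_s-\gamma\int(\alpha-\bar\alpha_s)\dv\bs\xi+O(\E_s+|\rr|),\qquad W_s:=\big((\gamma-1)\bar h_s+\gamma\big)\dv\bs\xi+\theta\bar h_s'-\Phi_s .
\]

In $B_R$ we have $(\gamma-1)\bar h+\gamma=\gamma\bar\rho^{\gamma-1}$ and $\bar h''=-4\pi\bar\rho-2\bar h'/r$. These give $W_0'=-L\theta=\lambda\theta$. So $W_0=\lambda F+c_0$ in $B_R$ for some constant $c_0$, and evaluating at $r=R$ gives $c_0$ when $\lambda=0$. The function $W_0-\lambda F-c_0$ is bounded and Lipschitz on $\R^3$, and $\|W_s-W_0\|_{L^\infty}+|R_s-R|\lesssim|s|$. Therefore
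\[
|W_s-\lambda F-c_0|\lesssim\varpi_s\mb 1_{\{r>R_s\}}+|s|,\qquad|\dv\bs\xi|\lesssim\varpi_s+|s|.
\]
The claim now follows from \eqref{L1}.
\end{proof}

In the next two propositions, a \emph{trapped} solution on $[0,T]$ means a radial admissible solution with $D(\rho(t)-\bar\rho)\le\delta$ for all $t$ and $\T(\rho(t))\le\delta_0$ for almost all $t$. Here $\delta_0$ comes from Proposition \ref{coercive}, and $\delta\le\delta_0$ is a small constant independent of $\eps$. For data with $\HH=O(\eps^2)$, \eqref{H} gives $\E+|\rr|\lesssim\eps^2+\delta$ along a trapped solution.

The first proposition applies the bootstrap of Guo and Strauss \cite{GS} to the moments.

\begin{proposition}[Growing modes]\label{growing}
Let $\kappa>\kappa_*$ and let $\theta_1$ be the normalised lowest eigenfunction of $L$. A trapped solution on $[0,T]$ with data $U_\eps=(\bar\rho,\bar\alpha,\eps\theta_1\mb e_r)$ has $T\lesssim\log(1/\eps)$.
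\end{proposition}
\begin{proof}
Let $-\lambda_1\le\dots\le-\lambda_k\le0$ be the non-positive eigenvalues of $L$. Let $\theta_i$ be orthonormal eigenfunctions, with associated functions $F_i$ and moments $a_i$. By Lemma \ref{radial}, $\omega:=\sqrt{\lambda_1}>0$. By \eqref{pair}, the radial case of Proposition \ref{coercive} applies to the $F_i$.

Since $\int\sigma=0$ and $\HH(U_\eps)=\eps^2/2$, we get $\E+|\rr|\lesssim\eps^2+|a|^2$, where $a=(a_1,\dots,a_k)$. Lemma \ref{moment} with $s=0$ gives
\[
a_i''=\lambda_ia_i+O(\eps^2+|a|^2),\qquad a_i(0)=0,\qquad a_i'(0)=\eps\delta_{i1}.
\]
The fundamental solutions, $\sinh(\sqrt{\lambda_i}t)/\sqrt{\lambda_i}$ or $t$, are at most $\exp(\omega t)/(2\omega)$. So, for as long as $|a|\le\eps\exp(\omega t)/\omega$, Duhamel's formula gives
\[
\big|a_i(t)-\delta_{i1}\eps\sinh(\omega t)/\omega\big|\lesssim\eps^2\exp(2\omega t).
\]
By continuity, both bounds persist up to the time $T_1$ at which $\eps\exp(\omega T_1)=\delta_1$, where $\delta_1$ is a small constant independent of $\eps$ and $\delta$. If $T\ge T_1$, then for small $\eps$
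\[
\delta_1/(4\omega)\le a_1(T_1)\lesssim D(\sigma(T_1))^{1/2}\le\delta^{1/2}.
\]
This is false for small $\delta$, so $T<T_1$.
\end{proof}

Nonlinear instability at a degenerate point of a family of equilibria is known for solitary waves \cite{CP}. In our setting it takes the following form.

\begin{proposition}[The turning point]\label{turning}
Let $\kappa=\kappa_*$ and let $\chi\in C_c^\infty(B_R)$ be radial and non-negative, with $\int\chi=1$. A trapped solution on $[0,T]$ with data $U_\eps=(\bar\rho+\eps\chi,\bar\alpha,\mb 0)$ has $T\lesssim\eps^{-1/2}$.
\end{proposition}
\begin{proof}
Take $\theta=\theta_\kappa$. Then $\lambda=0$ and $c_0>0$. By Lemma \ref{radial} and \eqref{pair}, the radial case of Proposition \ref{coercive} applies to the single function $F$.

We first choose the reference star at each time. We have $\int\bar\rho_sF=-\int_0^\infty\bar m_s\theta\dd r$. Since $\partial_\kappa M_\kappa=0$, its derivative at $s=0$ is $\int_{B_R}\bar\rho\theta^2>0$. As $|a(t)|\lesssim\delta^{1/2}$, the intermediate value theorem gives $s=s(t)$ with
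\[
\int\sigma_sF=0,\qquad|s|\lesssim\delta^{1/2}.
\]
No regularity of $s(t)$ will be needed. We have $D(\bar\rho_s-\bar\rho_{s'})=\int_0^\infty(\bar m_s-\bar m_{s'})^2r^{-2}\dd r\lesssim|s-s'|^2$, so $D(\sigma_s)\lesssim\delta$. Because the mass has a non-degenerate maximum at $\kappa_*$, the excess mass satisfies
\[
X:=\int\sigma_s=\eps+M_\kappa-M_{\kappa+s}\ge\eps+cs^2
\]
for some $c>0$, and $X\lesssim\eps+\delta$.

Next we estimate the energy relative to this star. By \eqref{iota} and \eqref{H}, $\HH_s(\bar U_{s'})=O(|s-s'|^2)$. Hence $\partial_sE(\bar U_s)=\mu_s\partial_sM_{\kappa+s}$, and
\[
\HH_s(\bar U_0)=\int_s^0(\mu_{s'}-\mu_s)\,\partial_{s'}M_{\kappa+s'}\dd s'=O(|s|^3).
\]
It follows that
\[
\HH_s(U_\eps)=\HH_0(U_\eps)+(\mu_0-\mu_s)\eps+\HH_s(\bar U_0)=O(\eps^2+|s|\eps+|s|^3)=O(X^{3/2}).
\]
The energy inequality and Proposition \ref{coercive} give $\E_s+|\rr|\lesssim X^{3/2}$. By Lemma \ref{moment}, for small $\eps$ and $\delta$,
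\[
a''=c_0X+O(X^{5/4})\ge c_0\eps/2\qquad\text{almost everywhere on }[0,T].
\]
Since $a'(0)=0$ and $|a|\lesssim\delta^{1/2}$, this forces $\eps T^2\lesssim1$.
\end{proof}

\subsection{Collapse of a small core for $\gamma<6/5$}

We insert in the star a core so dense that it falls almost freely. Pressureless collapse is also the leading order of the solutions in \cite{GHJ}, and a homogeneous core is used for the Vlasov--Poisson system in \cite{RT}. What matters here is that for $\gamma<6/5$ such a core can have arbitrarily small energy.

We use two standard facts about symmetric hyperbolic systems with smooth coefficients in one space dimension; see \cite[Chapter 2]{Majda}. First, smooth solutions are unique in domains of determinacy. Second, let $V^*$ be a solution on $[0,\tau_1]\times\R$ with bounded derivatives of all orders. Then data which differ from $V^*(0)$ by a $C_c^\infty$ function that is small in $H^2$ launch a smooth solution $V$ on $[0,\tau_1]$, and $\|V-V^*\|_{H^2}\le C\|V(0)-V^*(0)\|_{H^2}$. This follows from the $H^2$ energy estimate for $V-V^*$ and the continuation criterion.

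\begin{proposition}[Collapse]\label{collapse}
Part iii of Theorem \ref{main} holds.
\end{proposition}
\begin{proof}
\emph{Step 1: the data.} Fix a small $\eps$, let $K\to\infty$, and put $\ell=(\eps/K^2)^{1/5}$. Let $\beta>0$ be smooth and non-increasing, with $\beta(y)=1$ for $y\le1$ and $\beta(y)=y^{-4}$ for $y\ge2$. Let $\chi_1$ be a cutoff equal to $1$ for $r\le R/4$ and to $0$ for $r\ge R/2$. Let $\chi_2\ge0$ be a non-zero bump supported in $R/4<r<R/2$. Take zero initial velocity and
\[
\rho_0=\bar\rho+(K-\bar\rho)\beta(r/\ell)\chi_1-c_K\chi_2\qquad\text{in }B_R,
\]
where $c_K=O(K\ell^3)\to0$ is chosen so that the mass is $M_\kappa$. For large $K$ we have $1\le\rho_0\le K$, and $\rho_0=K$ for $r\le\ell$. For $r\ge R/2$, both $\rho_0$ and its enclosed mass agree with those of the star. Since $\gamma<6/5$,
\[
D(\rho_0-\bar\rho)\lesssim\|\rho_0-\bar\rho\|_{L^{6/5}}^2\lesssim K^2\ell^5=\eps,\qquad\I\lesssim K^\gamma\ell^3\log K\le K^{\gamma-6/5}\log K\to0 .
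\]
Hence $\E(U(0))\lesssim\eps$. Since $K\ell^4\to0$, for each $n\geq0$ we also have
\begin{equation}\label{symbol}
|(r\partial_r)^n\rho_0|\lesssim_n\rho_0,\qquad\big|(r\partial_r)^n\big(\rho_0-K\beta(r/\ell)\big)\big|\lesssim_n1\qquad\text{in }B_R.
\end{equation}

\emph{Step 2: rescaling.} Let $w=\int_1^\rho\sqrt\gamma\,s^{(\gamma-3)/2}\dd s$, so that the sound speed is $c=\sqrt\gamma+\frac{\gamma-1}2w$. With $m$ the enclosed mass, the radial equations are
\begin{equation}\label{radEP}
w_t+uw_r+c\dv u=0,\qquad u_t+uu_r+cw_r+\frac m{r^2}=0,\qquad m_t+um_r=0.
\end{equation}
Introduce
\[
\tau=\sqrt Kt,\qquad z=\log\frac r\ell,\qquad(v,\omega,g)=\frac{(u,w,\sqrt\gamma)}{r\sqrt K},\qquad b=\frac m{Kr^3},\qquad k=g+\frac{\gamma-1}2\omega .
\]
Then $V=(\omega,v,b,g)$ solves
\begin{equation}\label{sym}
\begin{aligned}
\omega_\tau+v\omega_z+kv_z+v\omega+3kv&=0,&\qquad b_\tau+vb_z+3vb&=0,\\
v_\tau+vv_z+k\omega_z+v^2+k\omega+b&=0,&g_\tau&=0.
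\end{aligned}
\end{equation}
This system is symmetric hyperbolic, with speeds $0$, $v$ and $v\pm k$, and it does not involve $K$.

\emph{Step 3: free fall.} Let $A$ solve $A''=-A^{-2}$ with $A(0)=1$ and $A'(0)=0$. It decreases to zero in finite time. Define $\tau_1$ by $A(\sqrt{4\pi/3}\,\tau_1)=\eps^2$, and let
\[
b_0(z)=4\pi\int_0^1\beta(y\exp z)\,y^2\dd y .
\]
This function is non-increasing, equals $4\pi/3$ for $z\le0$, and is $O(\exp(-3z))$ as $z\to\infty$.

We solve \eqref{sym} with $\omega=g=0$ and initial values $v=0$, $b=b_0$. The characteristics are $z+\log A(\sqrt{b_0(z)}\,\tau)$, and along them $b=b_0/A^3$. Since $b_0$ and $A$ are both non-increasing, the characteristic map has $z$-derivative at least $1$ for $\tau\le\tau_1$. We obtain a solution $V^*$ on $[0,\tau_1]\times\R$ with bounded derivatives of all orders. It satisfies
\begin{equation}\label{dust}
b^*(\tau_1,2\log\eps)=\frac{4\pi}3\eps^{-6},\qquad v^*\to0\ \text{ as }z\to\infty\text{, uniformly in }\tau.
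\end{equation}

\emph{Step 4: restoring the pressure.} Put $S=1+\sup|v^*|$ and $Z=2S\tau_1+1+2|\log\eps|$. These do not depend on $K$. Let $V_K$ be the data of Step 1 in the new variables. By \eqref{symbol}, with constants depending on $\eps$ and $n$,
\[
|\partial_z^n\omega_K|+|\partial_z^ng_K|\lesssim K^{(\gamma-6/5)/2}(\log K)\exp(-z),\qquad|\partial_z^n(b_K-b_0)|\lesssim K^{-1}.
\]
Let $\zeta$ be a cutoff equal to $1$ on $[-Z,\log(0.9R/\ell)]$ and supported in $(-Z-1,\log(R/\ell))$, with derivatives bounded uniformly in $K$. Its support has length $O(\log K)$, so $\zeta(V_K-V^*(0))\to0$ in $H^2(\R)$. For large $K$, the data $V^*(0)+\zeta(V_K-V^*(0))$ therefore launch a smooth solution $V$ on $[0,\tau_1]$, and $V-V^*\to0$ uniformly as $K\to\infty$. In particular its speeds are at most $S$.

\emph{Step 5: gluing.} On $[-Z,0]$ the data are those of the homogeneous solution
\[
\rho=K\tilde A^{-3},\qquad u=r\,\partial_t\tilde A/\tilde A,\qquad\tilde A(t)=A\big(\sqrt{4\pi K/3}\,t\big),
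\]
which solves \eqref{radEP} because it has no pressure gradient. By local uniqueness, $V$ coincides with it on the strip $0\le z+Z-S\tau_1\le1$ for all $\tau\le\tau_1$. For $R/2\le r\le0.9R$ the data are those of the star, and by \eqref{dust} the speeds of $V$ there tend to zero as $K\to\infty$. So $V$ coincides with the star for $0.6R\le r\le0.8R$.

Use the homogeneous solution inside the first strip, the star outside the second, and $V$ in between. This gives a smooth solution of \eqref{radEP} on $[0,T]\times\bar B_R$, where $T=\tau_1K^{-1/2}<\eps$. The sound speed stays positive, because $c_t+uc_r+\frac{\gamma-1}2c\dv u=0$. So $w$ determines a density $\rho>0$, which solves the continuity equation. The function $m_r/(4\pi r^2)$ solves the same equation with the same data, and hence equals $\rho$. We have therefore solved \eqref{EP} with $\Omega(t)=B_R$.

Finally, \eqref{dust} gives $m(T,\ell\eps^2)\ge K\ell^3$ for large $K$. Hence
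\[
D(\rho(T))=\int_0^\infty\frac{m^2}{r^2}\dd r\ge\frac{K^2\ell^6}{\ell\eps^2}=\frac1\eps .
\]
Since $N(\rho)^{1/2}\ge D(\rho)^{1/2}-D(\bar\rho)^{1/2}$, the proof is complete.
\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Part iii is Proposition \ref{collapse}. Since $\T=0$ for $\gamma\ge6/5$, we can prove i, ii and iv together, with $\eta=\delta_0$. We use the identity
\begin{equation}\label{shift}
D(\rho(\cdot+\mb y)-\bar\rho)=D(\rho)+D(\bar\rho)+2\int\rho(\mb x)\bar\phi(\mb x-\mb y)\dd\mb x .
\end{equation}

Let $\kappa<\kappa_*$. By Lemmas \ref{nonradial} and \ref{radial}, Proposition \ref{coercive} applies with $F_i=\partial_i\bar h$, $i=1,2,3$. The last integral in \eqref{shift} is a negative $C^1$ function of $\mb y$ which vanishes at infinity, so it attains its minimum. After translating a minimum point to the origin, we have $D(\sigma)=N(\rho)$ and $\int\sigma F_i=0$.

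The functionals $\HH$ and $M$ are translation invariant. So \eqref{H} and \eqref{L1} give
\[
\HH(U(0))\le\E_*(U(0)),\qquad|M(U(0))-M_\kappa|^2\lesssim\E_*(U(0)).
\]
The energy inequality and \eqref{coer} now yield
\[
\E_*(U(t))+|\rr(t)|\le C\,\E_*(U(0))\qquad\text{for almost every }t\text{ with }N(\rho(t))\le\delta_0.
\]
Choose $\delta$ with $\max\{1,C\}\,\delta<\delta_0/2$. The set of times at which $\delta_0/2<N(\rho(t))<\delta_0$ is open and has measure zero, so it is empty. As $N(\rho(t))$ is continuous and starts below $\delta_0/2$, it never exceeds $\delta_0/2$. This proves stability.

Let $\kappa\ge\kappa_*$. If $\rho$ is radial, the last integral in \eqref{shift} is a radial subharmonic function of $\mb y$. It is therefore smallest at $\mb y=\mb 0$, and $N(\rho)=D(\rho-\bar\rho)$. So a radial solution with $N(\rho(t))\le\delta$ and $\T(\rho(t))\le\eta$ is trapped. The data in Propositions \ref{growing} and \ref{turning} have $\E(U_\eps)\lesssim\eps^2$, and those propositions give the stated escape times.
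\end{proof}

\appendix
\section{Appendix}

\subsection{Existence of admissible solutions}

We obtain solutions as semiclassical limits of a Schr\"odinger--Poisson equation, through the Madelung transform; compare \cite{Zhang}.

\begin{proof}[Proof of Theorem \ref{exist}]
\emph{Approximate solutions.} Let $e_+(\rho)=e(\max\{\rho,1\})$. This function is convex, and $e_+'$ is locally Lipschitz. For $\hbar>0$ consider
\[
i\hbar\partial_t\psi=-\frac{\hbar^2}2\Delta\psi+\big(e_+'(|\psi|^2)+\phi_{|\psi|^2}\big)\psi .
\]
The local nonlinearity is defocusing and at most cubic, and the Hartree term is mass subcritical. By \cite[Sections 4.3 and 6.1]{Cazenave}, data in $H^1(\R^3)$ launch a unique solution in $C([0,\infty);H^1)$. It conserves the mass and the energy
\[
E^\hbar=\int\Big(\frac{\hbar^2}2|\nabla\psi|^2+e_+(|\psi|^2)\Big)-\frac12D(|\psi|^2).
\]
Put
\[
\rho^\hbar=|\psi|^2,\quad\alpha^\hbar=\min\{\rho^\hbar,1\},\quad\mb j^\hbar=\hbar\operatorname{Im}(\bar\psi\nabla\psi),\quad\mb S^\hbar=\hbar^2\operatorname{Re}(\nabla\bar\psi\otimes\nabla\psi).
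\]
Then $\alpha^\hbar e(\rho^\hbar/\alpha^\hbar)=e_+(\rho^\hbar)$, and $\mb S^\hbar\ge\mb j^\hbar\otimes\mb j^\hbar/\rho^\hbar$ by the Cauchy--Schwarz inequality. The nonlinear terms lie in $C_tL^2_x$, so the usual local conservation laws follow by mollification:
\begin{equation}\label{Madelung}
\begin{gathered}
\partial_t\rho^\hbar+\dv\mb j^\hbar=0,\\
\partial_t\mb j^\hbar+\dv\Big(\mb S^\hbar+\big((\gamma-1)e_+(\rho^\hbar)+\gamma(\rho^\hbar-\alpha^\hbar)\big)I+\mb G[\rho^\hbar]\Big)=\frac{\hbar^2}4\nabla\Delta\rho^\hbar .
\end{gathered}
\end{equation}

\emph{Data.} We have $e_+(\rho_0)\le\alpha_0e(\varrho_0)$ by convexity, and hence $\rho_0\in L^1\cap L^\gamma$. Approximate $\mb u_0$ in $L^2(\rho_0\dd\mb x)$ by a bounded field which is constant on each cube of a grid. Then approximate $\sqrt{\rho_0}$ in $L^2\cap L^{2\gamma}$ by a smooth $A\ge0$ supported in the interiors of finitely many cubes. On the support of $A$, the step field is the gradient of a smooth function $\varphi$. For radial data use spherical shells, and take $A$ and $\varphi$ radial. Set $\psi(0)=A\exp(i\varphi/\hbar)$. Along a diagonal sequence $\hbar\to0$ we get
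\[
\rho^\hbar(0)\to\rho_0\ \text{ in }L^1\cap L^\gamma,\qquad\mb j^\hbar(0)\to\rho_0\mb u_0\ \text{ in }L^1,\qquad\limsup E^\hbar\le E(U_0).
\]

\emph{Compactness.} Let $T_\hbar\in(0,\infty]$ be the first time at which $D(\rho^\hbar)=K$, and freeze all quantities after that time. Along a subsequence, $T_\hbar\to T\in[0,\infty]$. Conservation of mass and energy bounds $\mb S^\hbar$ and $e_+(\rho^\hbar)$ in $L^1$, $\rho^\hbar$ in $L^1\cap L^\gamma$, and $\mb j^\hbar$ in $L^1\cap L^{2\gamma/(\gamma+1)}$, uniformly in $t$.

By the continuity equation, $\rho^\hbar$ is uniformly tight on bounded time intervals and equicontinuous in time as a distribution. Since $\gamma>6/5$, tight bounded subsets of $L^1\cap L^\gamma$ are precompact in $\dot H^{-1}$. By the Arzel\`a--Ascoli theorem, a subsequence of $\rho^\hbar$ converges to some $\rho$ in $\dot H^{-1}$, locally uniformly in time, and no mass is lost. In particular $T>0$, $D(\rho(T))=K$ if $T<\infty$, and $\mb G[\rho^\hbar]\to\mb G[\rho]$ in $L^1$.

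Passing to a further subsequence, $\alpha^\hbar$ and $\mb j^\hbar$ have weak-$*$ limits $\alpha$ and $\mb j$. Likewise $\mb S^\hbar$ and $e_+(\rho^\hbar)$ have weak-$*$ limits $\mb S$ and $\mathfrak e$, which are bounded functions of time with values in finite measures.

\emph{The limit.} The functions $(\rho,\alpha)\mapsto\alpha e(\rho/\alpha)$ and $(\rho,\mb j)\mapsto|\mb j\cdot\mb n|^2/\rho$, for $\mb n\in\R^3$, are convex. They are lower semicontinuous if, when the denominator vanishes, they are given the value $0$ for zero numerator and $+\infty$ otherwise. It follows that $\rho=\alpha\varrho$ and $\mb j=\rho\mb u$ for some $\varrho$ and $\mb u$, with
\[
\mathfrak e\ge\alpha e(\varrho),\qquad\mb S\ge\rho\mb u\otimes\mb u .
\]
Define
\[
\rr:=(\mb S-\rho\mb u\otimes\mb u)+(\gamma-1)(\mathfrak e-\alpha e(\varrho))I\ge0 .
\]
By \eqref{press}, the limit of \eqref{Madelung} is b) of Definition \ref{adm}. Since $\gamma\le2$,
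\[
\tfrac13\tr\rr\le\tfrac12\tr(\mb S-\rho\mb u\otimes\mb u)+(\mathfrak e-\alpha e(\varrho)).
\]
So the limit of the energy identity gives c). On the remaining null set of times $t>0$ we complete $\rho(t)$ to a state by taking $\alpha=\min\{\rho,1\}$ and $\mb u=\mb 0$, and we set $U(0)=U_0$. Radial data give radial $\psi$ by uniqueness, and hence a radial limit.
\end{proof}

\end{document}
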